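\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Ric{\mathrm{Ric}}
\newcommand\II{\mathrm{II}}
\newcommand\e{\mathrm{e}}
\newcommand\vd{\mathrm{d}}
\newcommand\R{\mathbb{R}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator\Hess{Hess}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\rank{rank}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\diam{diam}

\title{Uniform bounds for all spectral gaps\\ on manifolds with a boundary and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
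\maketitle

\begin{abstract}
Consider a compact weighted Riemannian manifold, closed or with convex Neumann boundary, whose Bakry-\'Emery Ricci tensor is at least $-K$. We prove that its eigenvalues satisfy $\sqrt{\lambda_{k+l}}-\sqrt{\lambda_k}\le C\sqrt{\lambda_l+K}$ for all $k$ and $l$, with an absolute constant $C$. Similar results hold for Dirichlet boundaries and on noncompact manifolds. As applications, we extend Buser's isoperimetric inequality from the first spectral gap to every gap, and we bound the rank of the unit spectral projection operators from below, uniformly in the frequency and in the dimension.
\end{abstract}

\section{Introduction}

Let $M$ be a connected Riemannian manifold of dimension $d$. For $V\in C^\infty(M)$, the operator $L:=\Delta+\nabla V$ is symmetric with respect to $\mu(\vd x):=\e^{V(x)}\vd x$. We assume throughout that
\[
\Ric^V:=\Ric-\Hess V\ge -K,\qquad K\ge0 .
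\]
For the moment let $M$ be compact, with empty or convex boundary, and let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the Neumann eigenvalues of $-L$. We call their square roots the frequencies of $M$. The letters $C$ and $c$ denote positive absolute constants. In particular, they never depend on $d$.

Cheng, Thalmaier and Thompson \cite{CTT} give two spectral applications of their uniform gradient estimates. The first concerns the bottom of the spectrum. Following Buser \cite{Buser}, Ledoux \cite{Ledoux} and Wang \cite{Wang04}, they compare $\lambda_1$ with Cheeger's isoperimetric constant $\kappa^N$, and their result yields
\begin{equation}\label{eq:buser}
\sqrt{\lambda_1}\le C\big(\kappa^N+\sqrt K\big).
\end{equation}
The second concerns the projections onto frequency bands $[s,s+1)$. It rests on spectral cluster estimates, whose constants involve much more of the geometry than a lower Ricci bound. This raises the question of whether such a bound alone controls the spectrum at high frequency, on the scale of a single band. Our main result, Theorem \ref{thm:N}, shows that it does:
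\begin{equation}\label{eq:main}
\sqrt{\lambda_{k+l}}-\sqrt{\lambda_k}\le C\sqrt{\lambda_l+K},\qquad k\ge0,\ l\ge1 .
\end{equation}
Thus, in nonnegative curvature, no gap between frequencies exceeds a universal multiple of the first one. In general, \eqref{eq:buser} is the case $k=0$ of the inequality
\begin{equation}\label{eq:allgaps}
\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\le C\big(\kappa^N+\sqrt K\big),\qquad k\ge0 .
\end{equation}
An interval shows that both estimates are optimal for all indices, up to the value of $C$. Theorem \ref{thm:D} is the Dirichlet version of \eqref{eq:main}, in which convexity is replaced by a lower bound on the weighted mean curvature. Theorem \ref{thm:open} treats arbitrary open subsets of noncompact manifolds.

The closest earlier results concern ratios. For $K=0$, Funano and Shioya \cite{FS} bounded $\lambda_k/\lambda_1$ in terms of $k$ alone, and Liu \cite{Liu} obtained the optimal order $Ck^2$. Summing \eqref{eq:main} with $l=1$ recovers this. For Euclidean convex domains, Funano \cite{Funano} has recently compared $\lambda_k$ with $\lambda_l$, and Tang and Zhang \cite{TZ} have found sharp constants for the lowest ratios. Bounds of this type leave room for gaps comparable to $\sqrt{\lambda_k}$. On a fixed closed manifold the gaps are bounded, by H\"ormander's theorem \cite{Hormander}, with a constant depending on the metric. Explicit gap estimates in the tradition of Payne, P\'olya and Weinberger \cite{PPW} use special structure, such as Euclidean coordinates, homogeneity or pinched sectional curvature; see \cite{Li,CZY}. To our knowledge, \eqref{eq:allgaps} is new even for $V=0$, $K=0$ and a constant depending on $d$.

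There is a related theory for noncompact manifolds. If $\Ric\ge0$, the essential spectrum of $-\Delta$ is $[0,\infty)$, by a theorem of J.~Wang \cite{JWang} which was extended in \cite{LZ,CL}. Under bounded curvature it can have arbitrarily many gaps \cite{ST}. Corollary \ref{cor:open} shows that, measured in frequency, each gap has length at most $C\sqrt{dK}$.

To bound a gap, one has to produce an approximate eigenfunction at a prescribed frequency $\xi$. The test functions in \cite{JWang,LZ,CL} are cut-offs of $\e^{i\xi\rho}$, with $\rho$ a distance function. Because of the cut locus, their errors are controlled in $L^1$, whereas \eqref{eq:main} calls for control in $L^2$. We replace $\rho$ by a solution of the eikonal equation with viscosity $1/\xi$, and use an adjoint equation to build a bounded amplitude that suppresses the region where the error is large. The use of forward and backward viscous solutions to construct quasimodes appears in Evans's work on the torus \cite{Evans04}, and testing against the adjoint solution is his nonlinear adjoint method \cite{Evans10}. The resulting Hessian bound is also akin to those of Colding and Naber \cite{CN}. The main new step is Theorem \ref{thm:wave}, which turns uniform gradient estimates for the two solutions into a dimension-free $L^2$ bound for the error. A localization argument and the Borsuk-Ulam theorem then give \eqref{eq:main}.

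Section \ref{sec:waves} constructs these approximate plane waves, first without a boundary and then for Dirichlet and Neumann boundaries. Section \ref{sec:gaps} proves the gap estimates. The applications to isoperimetric inequalities and to spectral projections are in Subsections \ref{ss:iso} and \ref{ss:proj}.

\section{Approximate plane waves}\label{sec:waves}

Integrals and the $L^2$ norm $\|\cdot\|$ refer to $\mu$, or to the induced measure on $\partial M$, and $\dv$ is the divergence with respect to $\mu$. The boundary is smooth, with inward unit normal $N$ and second fundamental form $\II(X,Y)=-\la\nabla_XN,Y\ra$. It is convex if $\II\ge0$. Its weighted mean curvature is $H^V:=\tr\II-NV$. We shall use Bochner's formula
\begin{equation}\label{eq:bochner}
\Gamma_2(u):=\tfrac12L|\nabla u|^2-\la\nabla u,\nabla Lu\ra=|\Hess u|^2+\Ric^V(\nabla u,\nabla u)
\end{equation}
and the identity
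\begin{equation}\label{eq:II}
N|\nabla u|^2=2\,\II(\nabla u,\nabla u)\qquad\text{if } Nu=0\text{ on }\partial M .
\end{equation}

\begin{definition}\label{def:pair}
Let $\delta>0$, $\delta^2\ge K$ and $\xi\ge8\delta$. For real $\phi,\psi\in C^\infty(M)$ set
\[
A:=\e^{\xi(\psi-\phi)},\qquad p:=\xi(1-|\nabla\phi|^2),\qquad q:=\xi(1-|\nabla\psi|^2).
\]
We call $(\phi,\psi)$ a \emph{$(\xi,\delta)$-pair} on a relatively open set $O\subset M$ if, for some $\alpha\in C^\infty(M)$, the following hold on $O$:
\begin{gather}
L\phi=\alpha-p,\qquad L\psi=\alpha+q+\delta-\delta/A,\label{eq:pair}\\
0\le\alpha\le\delta,\qquad|\nabla\alpha|\le\delta^2,\qquad A\le1,\qquad p\ge0,\qquad q\ge-8\delta.\label{eq:bounds}
\end{gather}
The associated \emph{plane wave} is $U:=A\,\e^{i\xi\phi}$.
\end{definition}

On $O$ we then have $|\nabla\phi|\le1$, $|\nabla\psi|\le\sqrt2$, $|U|\le1$ and $|\nabla U|\le C\xi$. The next theorem says that multiplication by $U$ moves slowly varying functions to frequency $\xi$, as multiplication by $\e^{i\xi x_1}$ does on $\R^d$. Write
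\[
\mathcal E_\xi(u,v):=\int\big(\la\nabla u,\nabla\bar v\ra-\xi^2u\bar v\big).
\]

\begin{theorem}\label{thm:wave}
Suppose $(\phi,\psi)$ is a $(\xi,\delta)$-pair on $O$. Let $w$ be a compactly supported Lipschitz function vanishing outside $O$, and set $B:=\|\nabla w\|+\delta\|w\|$. On $\partial M$, assume either that $w=0$, or that $\II\ge0$ and $N\phi=N\psi=0$. Then
\begin{equation}\label{eq:lower}
\delta\|w\|^2\le CB\,\|wU\|
\end{equation}
and, for all $v\in H^1(M)$,
\begin{equation}\label{eq:error}
|\mathcal E_\xi(wU,v)|\le CB\,\big\|1_O\,(|\nabla v|+\xi|v|)\big\| .
\end{equation}
\end{theorem}

\begin{proof}
All pointwise statements below are made on $O$. The first three steps involve only $|w|$, so there we take $w\ge0$. Set
\[
\sigma:=\phi-\psi,\qquad r:=\xi|\nabla\sigma|^2,\qquad J:=A\nabla(\phi+\psi).
\]
Then $|\nabla\sigma|\le3$, $|J|\le3A$ and
\begin{equation}\label{eq:algebra}
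\nabla A=-\xi A\nabla\sigma,\qquad 2\xi\la\nabla\phi,\nabla\sigma\ra=q-p+r,\qquad 2\xi\la\nabla\psi,\nabla\sigma\ra=q-p-r .
\end{equation}

\emph{Step 1: the lower bound.} By \eqref{eq:pair} and \eqref{eq:algebra},
\begin{equation}\label{eq:flux}
\dv J=A\,(L\phi+L\psi+p-q)=(2\alpha+\delta)A-\delta .
\end{equation}
Integrating against $w^2$ produces no boundary term, so
\[
\delta\|w\|^2=\int(2\alpha+\delta)Aw^2+2\int w\la\nabla w,J\ra\le CB\,\|wA\| .
\]
This is \eqref{eq:lower}.

\emph{Step 2: the Hessians.} Let $Q(u):=\Gamma_2(u)+K|\nabla u|^2$. By \eqref{eq:bochner}, this is a nonnegative quadratic form in the derivatives of $u$, and $Q(u)\ge|\Hess u|^2$. Define finite numbers $X,Y\ge0$ by
\begin{align*}
X^2&:=\int w^2A\big(Q(\phi)+Q(\psi)\big)+\int_{\partial M}w^2A\big(\II(\nabla\phi,\nabla\phi)+\II(\nabla\psi,\nabla\psi)\big),\\
Y&:=\big\|wA\,(p+|q|+r)\big\| .
\end{align*}
Inserting \eqref{eq:pair} into the definition of $\Gamma_2$ and using \eqref{eq:algebra}, we find
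\begin{align*}
2A\,\Gamma_2(\phi)&=\dv\big(A\nabla|\nabla\phi|^2\big)+\la J,\nabla p\ra-2A\la\nabla\phi,\nabla\alpha\ra,\\
2A\,\Gamma_2(\psi)&=\dv\big(A\nabla|\nabla\psi|^2\big)-\la J,\nabla q\ra-2A\la\nabla\psi,\nabla\alpha\ra+\delta(q-p-r).
\end{align*}
Add these identities and apply \eqref{eq:flux}. The term $\delta(q-p)$ cancels, leaving
\begin{align*}
2A\big(\Gamma_2(\phi)+\Gamma_2(\psi)\big)={}&\dv\Big(A\nabla\big(|\nabla\phi|^2+|\nabla\psi|^2\big)+(p-q)J\Big)\\
&+(2\alpha+\delta)A(q-p)-2\la J,\nabla\alpha\ra-\delta r .
\end{align*}
Integrate against $w^2$ and discard $-\delta r$. By \eqref{eq:II}, the boundary term on the right is $-2$ times the boundary integral in $X^2$. Since $A^2\le A$ and $K\le\delta^2$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:X}
X^2\le C\,(BX+BY+B^2).
\end{equation}

\emph{Step 3: the Laplacians.} Set
\[
z:=2r-L\sigma=p+q+2r+\delta-\delta/A .
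\]
The one-sided bounds $p,r\ge0$ and $q\ge-8\delta$ prevent cancellation in this sum. Together with $A\le1$, they give
\begin{equation}\label{eq:z}
A(p+|q|+r)\le A|z|+17\delta,\qquad A|z|\le2A(p+|q|+r)+\delta .
\end{equation}
From $\dv(A^2\nabla\sigma)=-A^2z$ and the definition of $\Gamma_2$ we obtain
\[
A^2z^2=A^2\big(\Gamma_2(\sigma)+2\xi\Hess\sigma(\nabla\sigma,\nabla\sigma)\big)-\dv\Big(A^2\big(z\nabla\sigma+\tfrac12\nabla|\nabla\sigma|^2\big)\Big).
\]
Integrate against $w^2$. The boundary term is $\int_{\partial M}w^2A^2\,\II(\nabla\sigma,\nabla\sigma)\le2X^2$. In the interior,
\[
\Gamma_2(\sigma)\le Q(\sigma)\le2Q(\phi)+2Q(\psi),\qquad \xi\,|\Hess\sigma(\nabla\sigma,\nabla\sigma)|\le r\,Q(\sigma)^{1/2}.
\]
With \eqref{eq:z} this yields $Y^2\le C(X^2+XY+BX+BY+B^2)$, whence $Y\le C(X+B)$. By \eqref{eq:X},
\begin{equation}\label{eq:Y}
X+Y\le CB .
\end{equation}

\emph{Step 4: the error.} By \eqref{eq:pair} and \eqref{eq:algebra},
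\[
(L+\xi^2)U=\xi U\big(2p+q+r+\delta-\delta/A+i(\alpha-q-r)\big).
\]
Hence $\|w(L+\xi^2)U\|\le C\xi B$, by \eqref{eq:Y}. Since $w\,NU=0$ on $\partial M$, integration by parts gives
\[
\mathcal E_\xi(wU,v)=\int U\la\nabla w,\nabla\bar v\ra-\int\bar v\,\la\nabla w,\nabla U\ra-\int\bar v\,w\,(L+\xi^2)U .
\]
Both $w$ and $\nabla w$ vanish almost everywhere outside $O$, so \eqref{eq:error} follows.
\end{proof}

\begin{remark}\label{rem:form}
Let $D\ge0$ be a self-adjoint operator and let $u$ lie in its domain. Suppose that
\[
|(Du,Dv)-\xi^2(u,v)|\le\varepsilon\,(\|Dv\|+\xi\|v\|)
\]
for all $v$ in the domain. Then $\|(D-\xi)u\|\le2\varepsilon$. Indeed, the left side equals $|((D-\xi)u,(D+\xi)v)|$, and we may take $v=(D+\xi)^{-1}(D-\xi)u$.
\end{remark}

\subsection{No boundary}

We start with noncompact manifolds, which carry a global pair. Closed manifolds are included in Subsection \ref{ss:N}.

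\begin{proposition}\label{prop:open}
Suppose $M$ is complete and noncompact, without boundary, and $V=0$. If $\delta>0$, $\delta^2\ge9dK$ and $\xi\ge8\delta$, then there is a $(\xi,\delta)$-pair on $M$.
\end{proposition}

\begin{proof}
By exhaustion and Harnack's inequality, the equation $\Delta a=(\xi^2-\delta\xi)a$ has a positive solution on $M$. The Li-Yau inequality \cite{LY} states that positive solutions $u$ of the heat equation satisfy
\[
|\nabla\log u|^2-\beta\,\partial_t\log u\le\frac{d\beta^2K}{\beta-1}+\frac{d\beta^2}{2t},\qquad\beta>1 .
\]
Apply it to $u=\e^{(\xi^2-\delta\xi)t}a$ with $\beta=1+\delta/(2\xi)$, and let $t\to\infty$. This gives $|\nabla\log a|\le\xi$. Thus $\phi:=-\xi^{-1}\log a$ satisfies $p\ge0$ and $\Delta\phi=\delta-p$. We take $\alpha:=\delta$.

Let $P_t=\e^{t\Delta}$ be the minimal heat semigroup and put $R_\nu:=\int_0^\infty\e^{-\nu t}P_t\,\vd t$. The function $b_0:=\e^{\xi\phi}$ satisfies $\Delta b_0\le(\xi^2+\delta\xi)b_0$, so $P_tb_0\le\e^{(\xi^2+\delta\xi)t}b_0$. With $\nu:=\xi^2+2\delta\xi$, the functions
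\[
b:=\delta\xi R_\nu b_0,\qquad\tilde b:=\delta\xi R_{\nu-K}b_0
\]
are therefore finite and smooth, and $0<b\le b_0$. Since $(\nu-\Delta)b=\delta\xi b_0$, the function $\psi:=\xi^{-1}\log b$ satisfies \eqref{eq:pair}, with $A\le1$.

Apply the gradient estimate $|\nabla P_tg|\le\e^{Kt}P_t|\nabla g|$ (see \cite{BGL}) to $g=\min\{b_0,n\}$ and let $n\to\infty$. We obtain $|\nabla b|\le\xi\tilde b$. By the resolvent identity,
\[
\tilde b=b+KR_{\nu-K}b\le b+\frac{K}{\delta\xi}\,\tilde b .
\]
Hence $|\nabla\psi|\le(1-\delta/\xi)^{-1}$, which implies $q\ge-8\delta$.
\end{proof}

\subsection{Dirichlet boundary}

On a compact manifold we impose the eikonal equation only where a given function $\chi\in C^\infty(M;[0,1])$ equals $1$. For $0<\gamma\le\delta\le\xi/8$, consider the equations
\begin{align}
L\phi&=\gamma^2\phi-\xi\chi\,(1-|\nabla\phi|^2)^+,\label{eq:phi}\\
Lb&=\xi\,(\xi+\gamma^2\phi+\delta)\,b-\delta\xi\,\e^{\xi\phi}.\label{eq:b}
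\end{align}
The term $\gamma^2\phi$ compensates for negative curvature.

\begin{proposition}\label{prop:D}
Suppose $M$ is compact with nonempty boundary, $H^V\ge-\theta$ for some $\theta\ge0$, and $\gamma\ge4(\sqrt K+\theta)$. Impose $\phi=\theta/\gamma^2$ and $b=\e^{\xi\phi}$ on $\partial M$. Then \eqref{eq:phi} and \eqref{eq:b} have a unique solution. It is smooth, and
\[
\phi\ge0,\qquad|\nabla\phi|\le1,\qquad b>0 .
\]
With $\psi:=\xi^{-1}\log b$, we obtain a $(\xi,\delta)$-pair on every open subset of $\{\chi=1,\ \gamma^2\phi\le\delta\}$. Both $\phi$ and $\psi$ depend continuously on $\chi$ in the uniform norm.
\end{proposition}

\begin{proof}
Put $\phi_0:=\theta/\gamma^2$ and let $\rho$ be the distance to $\partial M$. We have $L\rho=-H^V\le\theta$ on $\partial M$, and \eqref{eq:bochner} gives $(L\rho)'\le K$ along minimizing normal geodesics. So $L\rho\le\theta+K\rho$, and as usual this persists across the cut locus in the barrier sense. Thus, if $v\in C^2$ and $v-h(\rho)$ has an interior maximum at a point where $h$ is smooth and $h'(\rho)>0$, then at that point
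\begin{equation}\label{eq:barrier}
|\nabla v|=h'(\rho),\qquad Lv\le h''(\rho)+h'(\rho)(\theta+K\rho).
\end{equation}

\emph{The function $\phi$.} The nonlinear term in \eqref{eq:phi} is a bounded Lipschitz function of $\nabla\phi$. Schauder's fixed point theorem in $C^1(M)$ and elliptic regularity therefore give a solution in $C^2(M)$. By the maximum principle it is unique and nonnegative.

At a positive maximum of $\phi-\phi_0-\rho$, \eqref{eq:barrier} would give $|\nabla\phi|=1$, and then $\gamma^2\phi=L\phi\le\theta+K\rho$. This is impossible, so $\phi\le\phi_0+\rho$. At a positive maximum of $\phi_0((1-\gamma\rho)^+)^2-\phi$ we would have $\gamma\rho<1$, and \eqref{eq:barrier} would give
\[
L\phi\ge\phi_0(2\gamma^2-2\gamma\theta-2K)\ge\gamma^2\phi_0>\gamma^2\phi ,
\]
contrary to \eqref{eq:phi}. These two barriers show that $|\nabla\phi|\le1$ on $\partial M$.

On the set $\{|\nabla\phi|>1\}$ we have $L\phi=\gamma^2\phi$, and hence
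\begin{equation}\label{eq:maxphi}
\tfrac12L|\nabla\phi|^2\ge(\gamma^2-K)|\nabla\phi|^2>0 .
\end{equation}
So $|\nabla\phi|$ has no interior maximum greater than $1$, and $|\nabla\phi|\le1$ on $M$. The positive part in \eqref{eq:phi} can now be removed, and $\phi$ is smooth. With $\alpha:=\gamma^2\phi$ we have $L\phi=\alpha-\chi p\le\alpha$ and $|\nabla\alpha|\le\delta^2$.

\emph{The function $\psi$.} The linear equation \eqref{eq:b} has a unique solution, which is smooth and positive. It is equivalent to the second equation in \eqref{eq:pair}, on all of $M$. Since $L\phi\le\alpha$ and $|\nabla\phi|\le1$, the function $\e^{\xi\phi}$ is a supersolution of \eqref{eq:b}. Hence $A\le1$.

It remains to show that $q\ge-8\delta$. On $\partial M$ we have $N\psi\le N\phi\le1$. For a lower barrier, take
\[
h(\rho):=\rho+\xi^{-1}(2\delta\rho+\delta^2\rho^2),\qquad h'=1+y/\xi,\qquad y:=2(\delta+\delta^2\rho).
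\]
At an interior maximum of $-\psi-h(\rho)$, \eqref{eq:barrier} would give $q=-y(1+h')$ and $L\psi\ge-2\delta^2/\xi-h'y/2$, so that $L\psi-q>y$. But $L\psi-q\le\alpha\le\theta+\gamma^2\rho\le y/2$. Thus $\psi\ge\phi_0-h(\rho)$, so $N\psi\ge-1-2\delta/\xi$, and $q\ge-8\delta$ on $\partial M$.

Now consider an interior maximum of $|\nabla\psi|^2$ at which $q<0$. There $\nabla q=0$ and $|\nabla\psi|>1$. By \eqref{eq:bochner}, \eqref{eq:pair} and \eqref{eq:algebra},
\begin{equation}\label{eq:maxpsi}
0\ge\tfrac12L|\nabla\psi|^2=\Gamma_2(\psi)+\la\nabla\psi,\nabla\alpha\ra+\frac{\delta}{2A}(p+r-q)\ge-2\delta^2\Big(1+\frac{|q|}\xi\Big)+\frac\delta2|q| .
\end{equation}
Since $\xi\ge8\delta$, this gives $|q|\le8\delta$, as required.

Finally, the solutions $\phi$ form a precompact set in $C^1(M)$ as $\chi$ varies. By uniqueness $\phi$ depends continuously on $\chi$, and then so does $b$.
\end{proof}

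\subsection{Neumann boundary}\label{ss:N}

\begin{proposition}\label{prop:N}
Suppose $M$ is compact, with empty or convex boundary, and $\gamma\ge4\sqrt K$. Then the conclusions of Proposition \ref{prop:D} hold for the boundary conditions $N\phi=Nb=0$.
\end{proposition}

\begin{proof}
Suppose $v\in C^2(M)$ attains its maximum at a boundary point where $Nv\ge0$. Then $\nabla v=0$ there. Moreover $\Hess v$ is nonpositive on a half-space of directions, and hence in all directions. So $Lv\le0$, just as at an interior maximum.

Existence, uniqueness, continuity and the inequalities $\phi\ge0$ and $0<b\le\e^{\xi\phi}$ now follow as before. By \eqref{eq:II}, the observation above applies to $v=|\nabla\phi|^2$ and to $v=|\nabla\psi|^2$. Thus \eqref{eq:maxphi} and \eqref{eq:maxpsi} give $|\nabla\phi|\le1$ and $q\ge-8\delta$, and no barriers are needed.
\end{proof}

\section{Estimates for spectral gaps}\label{sec:gaps}

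\subsection{No boundary}

\begin{theorem}\label{thm:open}
Suppose $M$ is complete and noncompact, without boundary, with $V=0$ and $\Ric\ge-K$. Let $\Omega\subset M$ be open and let $\mathcal V\ge0$ be locally bounded and measurable on $\Omega$. Denote by $D$ the square root of the Friedrichs extension of $-\Delta+\mathcal V$ from $C_c^\infty(\Omega)$. Then
\[
\rank 1_{(s,\,s+C\delta)}(D)\ge\rank1_{[0,\delta]}(D)
\]
for all $s\ge0$ and all $\delta>0$ with $\delta^2\ge9dK$. The ranks may be infinite.
\end{theorem}

\begin{proof}
For $\xi\ge8\delta$, let $U$ be the plane wave given by Proposition \ref{prop:open}. Since $U$ and $\nabla U$ are bounded, multiplication by $U$ is continuous on the domain of $D$. So \eqref{eq:lower} and \eqref{eq:error} extend from $C_c^\infty(\Omega)$ to all $w$ in this domain.

Let $w$ belong to the range of $1_{[0,\delta]}(D)$. Then $B\le2\delta\|w\|$, so $\|w\|\le C\|wU\|$. The potential contributes
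\[
\Big|\int\mathcal V\,wU\bar v\Big|\le\|Dw\|\,\|Dv\|\le\delta\|w\|\,\|Dv\| .
\]
By \eqref{eq:error} and Remark \ref{rem:form}, we get $\|(D-\xi)wU\|\le C_1\delta\|wU\|$, with an absolute constant $C_1\ge4$. Take $\xi=s+2C_1\delta$. Then the linear map $w\mapsto1_{(s,\,s+4C_1\delta)}(D)(wU)$ is injective.
\end{proof}

\begin{corollary}\label{cor:open}
Let $M$ be as in Theorem \ref{thm:open}.
\begin{enumerate}
\item[$(1)$] The Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of any bounded open subset of $M$ satisfy
\[
\sqrt{\lambda_{k+l}}-\sqrt{\lambda_k}\le C\sqrt{\lambda_l+dK},\qquad k,l\ge1 .
\]
\item[$(2)$] For every $s\ge0$, the interval $[s,s+C\sqrt{dK}]$ meets the essential spectrum of $\sqrt{-\Delta}$ on $M$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1) take $\delta^2=\lambda_l+9dK$. For (2), Cheng's comparison theorem \cite{Cheng} bounds the first Dirichlet eigenvalue of any ball of radius $R$ by $(d-1)K/4+o(1)$ as $R\to\infty$. There are infinitely many disjoint balls of each radius, so $1_{[0,\delta]}(\sqrt{-\Delta})$ has infinite rank whenever $\delta^2>9dK$. Apply Theorem \ref{thm:open} and let $\delta^2\downarrow9dK$.
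\end{proof}

\subsection{Dirichlet and Neumann boundary}

From now on $M$ is compact and $V$ is arbitrary. For either boundary condition, $\lambda_1\le\lambda_2\le\cdots$ denote the positive eigenvalues of $-L$, and $\lambda_0:=0$.

\begin{theorem}\label{thm:D}
Suppose $\partial M\ne\emptyset$, $\Ric^V\ge-K$ and $H^V\ge-\theta$, where $K,\theta\ge0$. Then the Dirichlet eigenvalues satisfy
\[
\sqrt{\lambda_{k+l}}-\sqrt{\lambda_k}\le C\big(\sqrt{\lambda_l+K}+\theta\big)
\]
for all $k\ge0$ and $l\ge1$.
\end{theorem}

\begin{theorem}\label{thm:N}
Suppose $\partial M$ is empty or convex and $\Ric^V\ge-K$, where $K\ge0$. Then the Neumann eigenvalues satisfy
\[
\sqrt{\lambda_{k+l}}-\sqrt{\lambda_k}\le C\sqrt{\lambda_l+K}
\]
for all $k\ge0$ and $l\ge1$.
\end{theorem}

We prove the two theorems together, taking $\theta:=0$ in the Neumann case. Fix $l$ and set
\[
\omega:=\sqrt{\lambda_l}+\sqrt K+\theta .
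\]
Let $\mathbb S\cong S^{l-1}$ be the unit sphere in the real span of orthonormal real eigenfunctions for $\lambda_1,\dots,\lambda_l$. For $f\in\mathbb S$ write
\[
G:=|\nabla f|,\qquad T:=|\Hess f|+|Lf| .
\]
The plan is to attach to each $f$ an approximate eigenfunction of frequency $\xi$, living where $f$ is nearly affine on scales smaller than $1/\omega$. The first lemma allows us to find such a region.

\begin{lemma}\label{lem:hess}
For all $f\in\mathbb S$ we have $\|T\|\le4\omega\|G\|$.
\end{lemma}

\begin{proof}
Clearly $\|Lf\|^2\le\lambda_l\|G\|^2$. Since $Lf\,Nf=0$ on $\partial M$, integrating \eqref{eq:bochner} gives
\[
\int\Gamma_2(f)=\|Lf\|^2-\frac12\int_{\partial M}NG^2 .
\]
In the Neumann case $NG^2\ge0$. In the Dirichlet case, $f=Lf=0$ on $\partial M$ implies $\Hess f(N,N)=H^VNf$, and so $\frac12NG^2=H^VG^2\ge-\theta G^2$. To bound the resulting boundary integral, let $h_\varepsilon(t):=\max\{-1,\min\{1,t/\varepsilon\}\}$. The field $h_\varepsilon(f)\,G\,\nabla f$ vanishes on $\partial M$, so its divergence integrates to zero. Therefore
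\[
\varepsilon^{-1}\int_{\{|f|<\varepsilon\}}G^3\le\int GT .
\]
Letting $\varepsilon\downarrow0$ and applying Fatou's lemma in normal coordinates, we obtain $\int_{\partial M}G^2\le\|G\|\,\|T\|$. In both cases, then,
\[
\|\Hess f\|^2\le(\lambda_l+K)\|G\|^2+\theta\|G\|\,\|T\| .
\]
Thus $\|T\|^2\le4\omega^2\|G\|^2+2\omega\|G\|\,\|T\|$, and the claim follows.
\end{proof}

Fix smooth functions $\zeta$ and $\tilde\zeta$ with values in $[0,1]$, compactly supported in $(\frac12,4)$ and $(\frac14,8)$ respectively, such that $\zeta=1$ on $[1,2]$ and $\tilde\zeta=1$ on $[\frac12,4]$. For $j\in\mathbb Z$ define
\[
c_j(f):=\Big(400\,\omega^2\,4^j\int\zeta(2^{-j}G)^2-\int\tilde\zeta(2^{-j}G)\,T^2\Big)^+ .
\]
Each $c_j$ is continuous and even on $\mathbb S$. We have
\[
\sum_j4^j\zeta(2^{-j}G)^2\ge G^2/4,\qquad\sum_j\tilde\zeta(2^{-j}G)\le5 .
\]
Since $\|G\|>0$, Lemma \ref{lem:hess} shows that for each $f$ some $c_j(f)$ is positive. By compactness there is a finite set $\mathcal J\subset\mathbb Z$ such that $\sum_{j\in\mathcal J}c_j>0$ on $\mathbb S$.

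\begin{lemma}\label{lem:local}
There is an absolute constant $m\ge4$ with the following property. For all $\xi\ge8m^2\omega$ and $j\in\mathbb Z$, there is a continuous map $f\mapsto u_{j,f}$ from $\mathbb S$ to $L^2(\mu)$ such that $u_{j,f}$ lies in the form domain of $-L$ and vanishes outside
\[
O_{j,f}:=\big\{2^{j-1}<G<2^{j+2},\ \sin(2^{-j}m\omega f)>0\big\}.
\]
If $c_j(f)>0$, then $u_{j,f}\ne0$ and, for all $v\in H^1(M)$,
\begin{equation}\label{eq:local}
|\mathcal E_\xi(u_{j,f},v)|\le C\omega\,\|u_{j,f}\|\,\big\|1_{O_{j,f}}(|\nabla v|+\xi|v|)\big\| .
\end{equation}
\end{lemma}

\begin{proof}
Until $m$ is fixed, the constants $C$ do not depend on it. Set
\[
\gamma:=m\omega,\qquad\delta:=m^2\omega,\qquad W:=\zeta(2^{-j}G),\qquad\tau:=2^{-j}\gamma f .
\]
Fix a smooth $\chi_0\colon\R\to[0,1]$ with $\chi_0=1$ on $[0,\infty)$ and $\chi_0=0$ on $(-\infty,-\frac12]$. Apply Proposition \ref{prop:D} or \ref{prop:N} with $\chi:=\chi_0(\sin\tau)$, obtaining $\phi$, $\psi$ and $U$. Define
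\[
\eta:=\min\{1,\omega\phi\},\qquad w:=W(1-\eta)(\sin\tau)^+,\qquad u_{j,f}:=wU .
\]
This function is Lipschitz, depends continuously on $f$ and vanishes outside $O_{j,f}$. In the Dirichlet case $w=0$ on $\partial M$, because $\tau=0$ there. On $\{w>0\}$ we have $\chi=1$ and $\gamma^2\phi\le\gamma^2/\omega=\delta$, so $(\phi,\psi)$ is a $(\xi,\delta)$-pair on this set. By Theorem \ref{thm:wave}, it is therefore enough to show that
\begin{equation}\label{eq:goal}
w\ne0\quad\text{and}\quad\|\nabla w\|\le\delta\|w\|\qquad\text{whenever }c_j(f)>0 .
\end{equation}

Suppose $c_j(f)>0$. Then the $L^2$ norm of $2^{-j}T$ on $\{2^{j-1}\le G\le2^{j+2}\}$ is at most $20\omega\|W\|$. Consequently $\|\nabla W\|\le C\omega\|W\|$, and the smooth vector field $Z:=2^jW^2G^{-2}\nabla f$ satisfies
\[
|Z|\le2W^2,\qquad\int|\dv Z|\le C\omega\|W\|^2,\qquad\la Z,\nabla\tau\ra=\gamma W^2 .
\]
This forces $\tau$ to be almost equidistributed modulo $2\pi$. Indeed, let $g$ be continuous and $2\pi$-periodic with mean $\bar g$, and put $\Theta(t):=\int_0^t(g-\bar g)$. Let $h$ be Lipschitz on $M$, with $0\le h\le1$ and $|\nabla h|\le\omega$. For both boundary conditions, $\Theta(\tau)\la Z,N\ra=0$ on $\partial M$. Integration by parts gives
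\begin{equation}\label{eq:equi}
\Big|\int hW^2\big(g(\tau)-\bar g\big)\Big|=\frac1\gamma\Big|\int\Theta(\tau)\dv(hZ)\Big|\le\frac Cm\,\|g\|_\infty\|W\|^2 .
\end{equation}

Next we show that the factor $1-\eta$ removes little mass. Fix a smooth $2\pi$-periodic function $g_0\ge0$ of mean $1$, supported in $\{\sin\le-\frac12\}$, and put $F:=W^2g_0(\tau)$. On the support of $F$ we have $\chi=0$, so $L\phi=\gamma^2\phi$ there. Also $F\,N\phi=0$ on $\partial M$, and $|\nabla\tau|\le4\gamma$ on the support of $W$. Hence
\[
\gamma^2\int F\phi=-\int\la\nabla F,\nabla\phi\ra\le\int|\nabla F|\le C\gamma\|W\|^2 .
\]
It follows that $\int\eta F\le(C/m)\|W\|^2$. By \eqref{eq:equi} with $h=\eta$ and $g=g_0$,
\[
\int\eta W^2\le\frac Cm\|W\|^2 .
\]
Now use \eqref{eq:equi} with $h=1$ and $g=(\sin^+)^2$, whose mean is $\frac14$:
\[
\|w\|^2\ge\int W^2\big((\sin\tau)^+\big)^2-2\int\eta W^2\ge\Big(\frac14-\frac Cm\Big)\|W\|^2 .
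\]
On the other hand, $\|\nabla w\|\le Cm\omega\|W\|$. So \eqref{eq:goal} holds once $m$ is a sufficiently large absolute constant.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:D} and \ref{thm:N}]
Let $D:=\sqrt{-L}$ and $\xi\ge8m^2\omega$. For $a\in\{0,1,2\}$ and $f\in\mathbb S$ set
\[
u_a(f):=\sum_{j\in\mathcal J,\ j\equiv a\ (\mathrm{mod}\ 3)}c_j(f)\,\big(u_{j,f}-u_{j,-f}\big).
\]
Each $u_a$ is a continuous odd map from $\mathbb S$ to $L^2(\mu)$. For fixed $a$ and $f$, the sets $O_{j,\pm f}$ occurring in this sum are pairwise disjoint. In particular, $u_0(f)$, $u_1(f)$ and $u_2(f)$ are not all zero. Disjointness also allows us to sum \eqref{eq:local} by the Cauchy-Schwarz inequality. With Remark \ref{rem:form}, this gives
\[
\|(D-\xi)u_a(f)\|\le C_2\,\omega\,\|u_a(f)\|
\]
for an absolute constant $C_2$.

Let $\Pi$ be the spectral projection of $D$ onto $I_\xi:=(\xi-2C_2\omega,\ \xi+2C_2\omega)$, and let $n$ be its rank. By the last inequality, $\Pi u_a(f)=0$ implies $u_a(f)=0$. Thus
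\[
f\mapsto\big(\Pi u_0(f),\Pi u_1(f),\Pi u_2(f)\big)
\]
is a continuous odd map from $S^{l-1}$ to $\mathbb C^{3n}\setminus\{0\}$. The Borsuk-Ulam theorem gives $6n\ge l$.

So each interval $I_\xi$ with $\xi\ge8m^2\omega$ contains at least $l/6$ frequencies, counted with multiplicity. Take six adjacent intervals of this kind, the first starting at $\sqrt{\lambda_k}+8m^2\omega$. Together they contain at least $l$ frequencies, all larger than $\sqrt{\lambda_k}$. Therefore
\[
\sqrt{\lambda_{k+l}}\le\sqrt{\lambda_k}+(8m^2+24C_2)\,\omega .\qedhere
\]
\end{proof}

\begin{remark}
On an interval, $\sqrt{\lambda_{k+l}}-\sqrt{\lambda_k}=\sqrt{\lambda_l}$ for all $k$ and $l$, with either boundary condition. The curvature term cannot be omitted: on a hyperbolic surface of genus two with a short separating geodesic, $\lambda_1$ is arbitrarily small while $\lambda_2$ stays away from zero. We have not tried to optimize $C$, and we do not know whether $C=1$ is admissible in Theorem \ref{thm:N} when $K=0$ and $l=1$.
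\end{remark}

\subsection{Application: isoperimetric inequalities}\label{ss:iso}

Denote by $\mu_\partial$ the weighted area and, with $E$ running over smooth domains in $M$, set
\[
\kappa^D:=\inf_{\mu(E)>0}\frac{\mu_\partial(\partial E)}{\mu(E)},\qquad
\kappa^N:=\inf_{0<\mu(E)\le\mu(M)/2}\frac{\mu_\partial(\partial E\setminus\partial M)}{\mu(E)} .
\]
In the Dirichlet case choose $K_0,\theta_0\ge0$ with $\Ric\ge-K_0$ and $\tr\II\ge-\theta_0$, and put, as in \cite{CTT},
\[
\alpha_0:=\tfrac12\Big(\max\big\{\theta_0,\sqrt{(d-1)K_0}\big\}+\|\nabla V\|_\infty\Big).
\]
The next result shows that a sufficiently large gap anywhere in the spectrum forces an isoperimetric inequality.

\begin{theorem}
Suppose $\Ric^V\ge-K$ and let $k\ge0$.
\begin{enumerate}
\item[$(1)$] If $\partial M\ne\emptyset$, the Dirichlet eigenvalues satisfy $\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\le C(\kappa^D+\sqrt K+\alpha_0)$.
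\item[$(2)$] If $\partial M$ is empty or convex, the Neumann eigenvalues satisfy $\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\le C(\kappa^N+\sqrt K)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\kappa$ for the relevant isoperimetric constant, and put $\alpha_0:=0$ in the Neumann case. It is shown in \cite[Subsection 2.4]{CTT} that
\[
\kappa\ge\frac{c\,\min\{\sqrt{\lambda_1},\lambda_1\}}{\max\{\sqrt K,1\}+\alpha_0}.
\]
Applying this after rescaling the metric so that $\lambda_1=1$, we get $\lambda_1\le C\kappa(\sqrt{\lambda_1}+\sqrt K+\alpha_0)$. Hence $\sqrt{\lambda_1}\le C(\kappa+\sqrt K+\alpha_0)$. Now take $l=1$ in Theorem \ref{thm:D}, with $\theta=2\alpha_0$, or in Theorem \ref{thm:N}.
\end{proof}

Any other upper bound for $\lambda_1$ passes to all gaps in the same way.

\begin{corollary}
If $M$ is closed, $V=0$ and $\Ric\ge0$, then $\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\le Cd/\diam M$ for all $k\ge0$. The Neumann eigenvalues of any bounded convex domain $\Omega\subset\R^d$ satisfy \eqref{eq:main} with $K=0$, and in particular
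\[
\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\le C\,\|\mathrm{Cov}(\Omega)\|_{\mathrm{op}}^{-1/2},
\]
where $\mathrm{Cov}(\Omega)$ is the covariance matrix of the uniform distribution on $\Omega$.
\end{corollary}

\begin{proof}
The first claim follows from Cheng's bound $\lambda_1\le Cd^2/(\diam M)^2$, see \cite{Cheng}. For the second, approximate $\Omega$ by smooth convex domains, along which the Neumann eigenvalues converge. Linear test functions give $\lambda_1\le\|\mathrm{Cov}(\Omega)\|_{\mathrm{op}}^{-1}$.
\end{proof}

\subsection{Application: spectral projection operators}\label{ss:proj}

For $s\ge0$, let $\Pi_s:=1_{[s,s+1)}(\sqrt{-L})$ be the unit band spectral projection operator. Upper bounds for its gradient are given in \cite[Subsection 3.4]{CTT}. Our estimates bound its rank from below, by showing that the low spectrum is reproduced in every band.

\begin{theorem}
There is an absolute constant $c>0$ with the following property. If $M$ is as in Theorem \ref{thm:D} or Theorem \ref{thm:N}, and $\sqrt K+\theta\le c$, then
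\[
\rank\Pi_s\ge\#\{j\ge1:\sqrt{\lambda_j}\le c\}
\]
for all $s\ge0$.
\end{theorem}

\begin{proof}
Let $l$ be the number on the right. We may assume that $l\ge1$ and, taking $c<1$, that $s>0$. Let $k\ge0$ be the largest index with $\sqrt{\lambda_k}<s$. For $c$ small enough, Theorems \ref{thm:D} and \ref{thm:N} give $\sqrt{\lambda_{k+l}}<s+1$. Thus $\sqrt{\lambda_{k+1}},\dots,\sqrt{\lambda_{k+l}}$ all lie in $[s,s+1)$.
\end{proof}

By scaling, the same holds for bands of any width $h\ge(\sqrt K+\theta)/c$, with $c$ replaced by $ch$ on the right-hand side.

\end{document}
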